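\documentclass[11pt, a4paper]{article}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}[section]

\newcommand{\NF}{\mathrm{NF}}
\newcommand{\TST}{\mathrm{TST}}
\newcommand{\NCI}{\mathrm{NCI}}
\newcommand{\tp}{\mathrm{tp}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Pw}{\mathcal{P}}

\begin{document}
\title{$\NF$ does not prove that there are infinitely many infinite cardinals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We settle the question of whether Quine's set theory $\NF$ proves that there are infinitely many infinite cardinals. Working in $\mathrm{ZFC}$, we show that $\NF$ is consistent with the conjunction of the following statements:
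\begin{itemize}
\item[(A)] the set of all infinite cardinals is finite,
\item[(B)] $\mathfrak{m}+\mathfrak{m}=\mathfrak{m}$ for every infinite cardinal $\mathfrak{m}$,
\item[(C)] for every set $x$, either $x$ or its complement is the same size as the universe.
\end{itemize}
Since (A) fails in the $\omega$-models obtained by Holmes and Wilshaw, it is independent of $\NF$.
\end{abstract}

\section{Introduction}

Ernst Specker proved in \cite{spe53} that {\sl $\NF$ refutes the Axiom of Choice} and hence that {\sl $\NF$ proves that the universe $V$ is infinite}. Further infinite cardinals are easy to find. If $T|x|$ denotes the cardinal of the set of singletons of members of $x$, then Cantor's Theorem gives
$$|V| > T|V| > T^2|V| > \cdots,$$
so for each concrete $k$ it is a theorem of $\NF$ that there are at least $k$ infinite cardinals. But this sequence has an unstratified definition, and so do the sequences of sets obtained by iterating the power set operation or the construction of Hartogs. The collection $\NCI$ of all infinite cardinals, on the other hand, is a set. This leaves the following question, which belongs to the folklore of the subject and is associated particularly with Thomas Forster (see \cite{for95} and \cite{for21} for cardinal arithmetic in $\NF$).

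\begin{quote}{\bf Question}: Does $\NF$ prove that $\NCI$ is infinite?\end{quote}

\noindent We show that it does not.

When urelements are allowed the answer is known. Zachiri McKenzie \cite[Section 6]{mck15} showed that Jensen's $\mathrm{NFU}$ does not prove that $\NCI$ is infinite, even with the weak counting axiom $\mathrm{AxCount}_{\geq}$. In that setting one may assume Choice, so that only alephs need to be counted. In $\NF$ one may not, and failures of Choice tend to generate cardinals. For example, in $\mathrm{ZF}$ any finite bound on the size of antichains of cardinals implies Choice \cite{fo08}. Randall Holmes and Sky Wilshaw \cite{hw} have proved that $\NF$ is consistent and that it has an $\omega$-model. The sequence displayed above shows that $\NCI$ is infinite in every $\omega$-model, so their work supplies one half of an independence result. The other half requires a model of $\NF$ in which all of the cardinals can be listed.

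Our route to $\NF$ is through Holmes's {\sl tangled webs of cardinals}, which grew out of his reworking \cite{hol95} of Ronald Jensen's use of Ramsey's Theorem \cite{jen69}. We build webs of finite height in models of set theory with atoms that come from Fra\"{\i}ss\'{e} limits. The use of a homogeneous structure to control a choiceless model is familiar from \cite{plo69}, and layers of generic sets, each invisible from far enough below, appear in \cite{mon73}. The main new ingredient is a class of lattices whose elements serve as supports. They are designed so that every orbit contains a copy of one of finitely many standard sets, into which it also embeds. The construction does not use the theorem of Holmes and Wilshaw.

\section{Background and definitions}

Our metatheory is $\mathrm{ZFC}$. We write $X \preceq Y$ if there is an injection from $X$ to $Y$, and $X \approx Y$ if there is a bijection.

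\begin{definition}
The language $\mathcal{L}_{\TST}$ has a sort, called a type, for each natural number, and atomic formulae $x^n=y^n$ and $x^n \in y^{n+1}$. The theory $\TST$ consists of extensionality and full comprehension at each positive type. The sentence $\phi^+$ is the result of raising every type in $\phi$ by one, and Ambiguity is the scheme $\phi \iff \phi^+$.
\end{definition}

\begin{definition}
A formula of the language of set theory is stratified if it can be obtained from an $\mathcal{L}_{\TST}$-formula by erasing the types while keeping distinct variables distinct. The axioms of $\NF$ \cite{qui37} are extensionality and comprehension for stratified formulae.
\end{definition}

In both theories a cardinal is an equivalence class of sets under $\approx$. Statements (A), (B) and (C) of the abstract are stratified. We let $\Gamma$ consist of the three $\mathcal{L}_{\TST}$-sentences that make these assertions about the sets of type $1$.

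\begin{theorem}[Specker \cite{spe62}] \label{Th:Specker}
If a set of $\mathcal{L}_{\TST}$-sentences is consistent with $\TST+\mathrm{Ambiguity}$, then the set obtained from it by erasing types is consistent with $\NF$.
\end{theorem}

Let $\N$ be a transitive model of $\mathrm{ZFA}$, set theory with atoms and without Choice \cite{jec73}. Each set $X \in \N$ gives a model of $\TST$,
$$\mathcal{T}(X)= \langle X, \Pw(X), \Pw^2(X), \ldots \rangle,$$
in which the power sets are those of $\N$. It satisfies $\Gamma$ just when the following hold in $\N$:
\begin{itemize}
\item[(a)] the infinite subsets of $X$ fall into finitely many $\approx$-classes,
\item[(b)] $Y \times 2 \approx Y$ for every infinite $Y \subseteq X$,
\item[(c)] $Y \approx X$ or $X \setminus Y \approx X$ for every $Y \subseteq X$.
\end{itemize}

\begin{definition}
Let $h<\omega$. The tree $\T$ of height $h$ consists of the subsets of $\{0, \ldots, h\}$ that contain $h$. Its root is $o=\{h\}$, and the parent of $s \neq o$ is $s^-= s \setminus \{\min s\}$. We use $\T_r$ to denote the set consisting of $r$ and its descendants.
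\end{definition}

The next definition is a finite version of Holmes's notion, and the lemma after it is the argument of Jensen and Holmes.

\begin{definition}
A tangled web of height $h$ in $\N$ is a family of sets $X_s \in \N$, for $s \in \T \setminus \{o\}$, such that
\begin{itemize}
\item[(i)] $\Pw(X_s) \approx X_{s^-}$ in $\N$ whenever $s^- \neq o$,
\item[(ii)] if $s$ and $s'$ have at least $n+1$ elements and have the same $n+1$ least elements, then $\mathcal{T}(X_s)$ and $\mathcal{T}(X_{s'})$ agree on all sentences whose types are less than $n$.
\end{itemize}
\end{definition}

\begin{lemma} \label{Th:Ramsey}
Let $\Sigma$ be a finite set of $\mathcal{L}_{\TST}$-sentences. There is an $h$ such that every tangled web of height $h$ has a member $X_s$ with $\mathcal{T}(X_s) \models \phi \iff \phi^+$ for all $\phi \in \Sigma$.
\end{lemma}

\begin{proof}
Let $n$ exceed every type in $\Sigma$. Colour each $(n+1)$-element subset $v$ of $\{0, \ldots, h-1\}$ by the set of members of $\Sigma$ that are true in $\mathcal{T}(X_{v \cup \{h\}})$. If $h$ is large enough in terms of $n$ and $|\Sigma|$, Ramsey's Theorem gives a homogeneous set $H$ of size $n+2$. Put $s= H \cup \{h\}$. By (ii), $\mathcal{T}(X_s)$ and $\mathcal{T}(X_{s^-})$ agree on $\Sigma$. By (i), $\mathcal{T}(X_{s^-}) \models \phi$ if and only if $\mathcal{T}(X_s) \models \phi^+$.
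\end{proof}

Our task is therefore to produce, for every $h$, a tangled web all of whose members satisfy (a)--(c). We fix $h$ and its tree $\T$, and put $\kappa_s= \aleph_{\min s+1}$ for $s \in \T$.

\section{Bounded diagrams can be amalgamated} \label{Sec:Diagrams}

In this section we introduce the structures from which the atoms of our model will be assembled. They have one partial order for each node of $\T$. If $d$ belongs to a partial order, we write $[d]$ for $\{x \mid x \leq d\}$. A {\sl segment} is a non-empty finite union of sets of this form.

\begin{definition}
Let $K$ be a countable partial order with binary meets and a least element $0$. Suppose that each $d \in K$ is equipped with a surjection $\nu_d: \omega \longrightarrow [d]$ and a countable Boolean algebra $\B_d$ of subsets of $[d]$. A subset $X$ of a segment $U$ is tame in $U$ if $X \cap [c] \in \B_c$ for all $c \in U$. We say that $K$ is a layer if
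\begin{itemize}
\item[(L1)] $K$ is a segment, and there is a finite bound on the lengths of its chains,
\item[(L2)] $\{d\} \in \B_d$, and every member of $\B_d$ is tame in $[d]$,
\item[(L3)] if $X$ is tame in a segment $U \subseteq [d]$, then $X= Y \cap U$ for some $Y \in \B_d$.
\end{itemize}
A relation between two layers is tame on $[c] \times [d]$ if its intersection with $[c] \times [d]$ is a finite union of products $X \times Y$ with $X \in \B_c$ and $Y \in \B_d$.
\end{definition}

\begin{lemma} \label{Th:Extension}
Let $K$ and $K'$ be layers.
\begin{itemize}
\item[(i)] If $X$ is tame in a segment $U \subseteq K$, then $X= Y \cap U$ for some $Y$ that is tame in $K$.
\item[(ii)] Let $W= \bigcup_{i<n} [a_i] \times [b_i] \subseteq K \times K'$ and let $S \subseteq W$ be tame on each $[a_i] \times [b_i]$. Then $S= S^* \cap W$, where $S^*$ is a finite union of products $X \times Y$ with $X$ tame in $K$ and $Y$ tame in $K'$.
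\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $d \in K$. Since $K$ has meets, $U \cap [d]$ is a segment. By (L3) there is a $Y \in \B_d$ with $Y \cap U= X \cap [d]$. Then $X \cup Y$ is tame in $U \cup [d]$ and meets $U$ in $X$. By (L1), finitely many such steps exhaust $K$.

(ii) Map $K$ into the Stone space of its algebra of tame sets in the natural way, and let $\overline{a}$ be the closure of the image of $[a]$. So $\overline{a}$ consists of the ultrafilters all of whose members meet $[a]$. Do the same for $K'$. We claim that
$$\overline{a} \cap \overline{a'}= \overline{a \wedge a'}.$$
One inclusion is clear. For the other, suppose that an ultrafilter has a member $X$ that is disjoint from $[a \wedge a']$. Then $X \cap [a]$ is tame in $[a] \cup [a']$, and (i) extends it to a tame set $Y$. Now $Y$ misses $[a']$, the set $X \setminus Y$ misses $[a]$, and the ultrafilter contains one of the two. This proves the claim.

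Put $F_i= \overline{a_i} \times \overline{b_i}$. By (i), there is a clopen subset $O_i$ of the product of the two Stone spaces that induces $S$ on $[a_i] \times [b_i]$. The sets $O_i$ and $O_j$ agree on the image of $[a_i \wedge a_j] \times [b_i \wedge b_j]$. Hence they agree on its closure, which by the claim is $F_i \cap F_j$. So the compact sets $\bigcup_i (F_i \cap O_i)$ and $\bigcup_i (F_i \setminus O_i)$ are disjoint. A clopen set that contains the first and misses the second is a finite union of clopen rectangles, and induces the required $S^*$.
\end{proof}

\begin{definition} \label{Df:Diagram}
Suppose that we are given disjoint layers $K_s$ and maps $\chi: K_s \longrightarrow \kappa_s$ for $s \in \T$, together with order-preserving maps $\lambda_s: K_{s^-} \longrightarrow K_s$ and relations $R \subseteq K_s \times K_{s^-}$ for $s \neq o$. For $c, c' \in K_s$, a copying map is an order isomorphism $j: [c] \longrightarrow [c']$ such that, for all $x \leq c$ and all children $t$ of $s$,
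$$\nu_{j(x)}= j \circ \nu_x, \quad \B_{j(x)}= \{j[X] \mid X \in \B_x\}, \quad \chi(j(x))= \chi(x), \quad \lambda_t(j(x))= \lambda_t(x).$$
We say that these data form a diagram if
\begin{itemize}
\item[(D1)] $\chi(0)=0$, $\lambda_s(0)=0$, and $R(x,0)$ never holds,
\item[(D2)] $R$ is tame on $[c] \times [d]$ for all $c \in K_s$ and $d \in K_{s^-}$,
\item[(D3)] whenever $b<c<d$ in $K_s$ and $\mathcal{F} \subseteq \B_d$ is finite, there are infinitely many $c' \leq d$ with the following two properties:
\begin{itemize}
\item $d$ is the only upper bound of $c$ and $c'$ in $[d]$;
\item some copying map $j: [c] \longrightarrow [c']$ fixes $[b]$ pointwise and satisfies $x \in X \iff j(x) \in X$ for all $x \leq c$ and $X \in \mathcal{F}$.
\end{itemize}
\end{itemize}
A subdiagram is given by segments $U_s \subseteq K_s$ with $\lambda_s[U_{s^-}] \subseteq U_s$. A diagram is bounded if each of its layers has a greatest element.
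\end{definition}

A subdiagram is itself a diagram. The layers of a bounded diagram are lattices, since they have meets, a greatest element and no infinite chains.

The relation $R$ will allow the points of one layer to name subsets of the layers of its children. The maps $\lambda_s$ and $\chi$ will allow a single point to carry all of the parameters needed to define such a subset. Condition (D3) will allow an arbitrarily large $d$ to be recovered from $c$ together with a copy of $c$, and the algebras $\B_d$ will ensure that this copy can be chosen to respect $R$.

\begin{lemma} \label{Th:Completion}
Let $K$ be a diagram. For each $s$ let $a_s \in K_s$ and $\alpha_s< \kappa_s$, and for each $s \neq o$ let $Y_s$ be tame in $K_{s^-}$ with $0 \notin Y_s$. Then $K$ is a subdiagram of a bounded diagram whose greatest elements $1_s$ lie outside $K$ and satisfy
\begin{itemize}
\item[(i)] $\nu_{1_s}(0)= a_s$ and $\chi(1_s)= \alpha_s$,
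\item[(ii)] $R(1_s, y) \iff y \in Y_s$ for all $y \in K_{s^-}$,
\item[(iii)] $\lambda_s(1_{s^-})= 1_s$.
\end{itemize}
If $K$ is bounded, then in place of (iii) we may require that $\lambda_s(1_{s^-})$ is the greatest element of $K_s$.
\end{lemma}

\begin{proof}
We first enlarge each layer separately. Fix $s$. We build layers $K_s=J_0 \subseteq J_1 \subseteq \cdots$. At stage $m$ we take a pair $b<c$ in $J_m$ and attach a new copy of $[c]$ along $[b]$. That is, we add a new point $j_m(x)$ for each $x \in [c] \setminus [b]$, put $j_m(x)=x$ for $x \leq b$, and declare $[j_m(x)]$ to be the image of $[x]$ under $j_m$. No new point is below an old one. We define $\nu$, $\B$, $\chi$ and the $\lambda_t$ at the new points so that $j_m$ is a copying map. The meet of $j_m(x)$ with an old point $y$ is $x \wedge b \wedge y$, and the meet of $j_m(x)$ and $j_m(x')$ is $j_m(x \wedge x')$. So $J_{m+1}$ is a layer. We arrange that every pair $b<c$ in $J= \bigcup_m J_m$ is treated at infinitely many stages. (If $K_s=\{0\}$, we put $J_m=K_s$ for all $m$.)

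There is a retraction of $J_{m+1}$ onto $J_m$ that sends $j_m(x)$ to $x$. Composing these gives retractions $\psi_m: J \longrightarrow J_m$. For each $x \in J$, the restriction of $\psi_m$ to $[x]$ is a copying map onto $[\psi_m(x)]$. Taking $m=0$, we see that the lengths of chains in $J$ are bounded, and that (L2), (L3) and (D3) hold for every $d \in J$.

Add a greatest element $1_s$ to $J$, and choose $\nu_{1_s}$ and $\chi(1_s)$ to satisfy (i). Let $\B_{1_s}$ consist of the sets $X$ such that
$$X \setminus \{1_s\}= \psi_m^{-1}[X_0] \textrm{ for some } m \textrm{ and some } X_0 \textrm{ that is tame in } J_m.$$
The preimage of a tame set under one of our retractions is tame. So $\B_{1_s}$ is an increasing union of countable Boolean algebras, and (L2) holds at $1_s$. A segment that omits $1_s$ lies in some $J_m$. Any set that is tame in it can be extended to $J_m$ by Lemma \ref{Th:Extension}(i) and then pulled back along $\psi_m$. This gives (L3) at $1_s$.

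We now check (D3) for $d=1_s$. Let $b<c$ in $J$ and let $\mathcal{F} \subseteq \B_{1_s}$ be finite. Choose a single $m$ that witnesses the membership in $\B_{1_s}$ of every $X \in \mathcal{F}$. Let $n \geq m$ be any of the infinitely many stages at which the pair $b<c$ is treated, and put $c'=j_n(c)$. Since $\psi_m \circ j_n= \psi_m$ on $[c]$, the map $j_n$ respects the members of $\mathcal{F}$. The points $c$ and $c'$ have no upper bound in $J_{n+1}$, because $c'$ is maximal there and $c \not\leq c'$. No later stage supplies a first upper bound, since the old points below a new point all lie below the old point along which the copy was attached. So $1_s$ is their only upper bound.

It remains to link the enlarged layers. All values of $\lambda_s$ defined so far lie in $K_s$, so either choice of $\lambda_s(1_{s^-})$ keeps $\lambda_s$ order-preserving. By (L1), (D2) and Lemma \ref{Th:Extension}(ii), the relation $R \subseteq K_s \times K_{s^-}$ is a finite union $\bigcup_i X_i \times X_i'$ of products of tame sets. We extend it to
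$$\bigcup_i \left(\psi_0^{-1}[X_i] \times \psi_0^{-1}[X_i']\right) \ \cup \ \left(\{1_s\} \times \psi_0^{-1}[Y_s]\right),$$
where each $\psi_0$ is the retraction of the appropriate layer. This relation satisfies (D1), (D2) and (ii).
\end{proof}

\begin{lemma} \label{Th:Gluing}
Let $K^1, \ldots, K^n$ be bounded diagrams such that the intersection of any two is a bounded subdiagram of both, on which they induce the same structure. Then there is a bounded diagram of which they are all subdiagrams.
\end{lemma}

\begin{proof}
Let $K_s= \bigcup_i K_s^i$, with the union of the orders. For $d \in K_s$, the set $[d]$ and the data attached to its points are the same in every $K^i$ that contains $d$. If $x \in K_s^i$, $y \in K_s^j$ and $a$ is the greatest element of $K_s^i \cap K_s^j$, then $(x \wedge a) \wedge (y \wedge a)$ is the meet of $x$ and $y$. So $K_s$ is a layer and (D3) holds. The relation $R$ is given consistently on the rectangles $K_s^i \times K_{s^-}^i$, which cover $K_s \times \{0\}$. Lemma \ref{Th:Extension}(ii) extends it to $K_s \times K_{s^-}$ so that (D1) and (D2) hold. Now apply Lemma \ref{Th:Completion}.
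\end{proof}

\section{The limit of the bounded diagrams yields a tangled web} \label{Sec:Web}

In this section we build a model of $\mathrm{ZFA}$ and find a tangled web in it. From now on the cardinals $\kappa_s$ are computed in the constructible universe $L$, and the results of Section \ref{Sec:Diagrams} are applied inside $L$. Put $\kappa= \kappa_o$. In $L$ we have $\kappa_s^{\aleph_0}= \kappa_s$, and $2^{\kappa_s} \leq \kappa_{s^-}$ for $s \neq o$.

We regard a bounded diagram as a first-order structure with one sort for each $s \in \T$. It has the constants $0$, the joins, the functions $\lambda_s$ and $x \mapsto \nu_x(n)$ for $n<\omega$, and the relations $R$. It also has unary predicates recording each possible value of $\chi(x)$ and of $\{\nu_x^{-1}[X] \mid X \in \B_x\}$. The substructures of a bounded diagram are then exactly its bounded subdiagrams, and each is generated by its finitely many greatest elements. In $L$ there are at most $\kappa$ symbols and at most $\kappa$ isomorphism types of bounded diagrams.

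Let $L[G]$ be the generic extension that collapses $\kappa$ to $\omega$ with finite conditions. In $L[G]$, let $\mathcal{K}$ be the class of structures isomorphic to bounded diagrams of $L$. Substructures of these diagrams, and embeddings between them, are determined by finitely many points and so belong to $L$. Thus $\mathcal{K}$ is closed under substructures, and Lemmata \ref{Th:Completion} and \ref{Th:Gluing} apply to its members. In particular $\mathcal{K}$ has the amalgamation property. It has the joint embedding property because, by (D1), the zeros form the same substructure in every member. By Fra\"{\i}ss\'{e}'s Theorem \cite[Section 7.1]{hod93}, there is in $L[G]$ a countable ultrahomogeneous structure $\M$ with age $\mathcal{K}$, and it is unique up to isomorphism. Any member of $\mathcal{K}$ that extends a finitely generated substructure of $\M$ embeds into $\M$ over that substructure. We write $Z_s$ for the sort of $\M$ with index $s$.

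\begin{definition}
A tuple $D= \langle d_s \mid s \in \T \rangle$ with $d_s \in Z_s$ is closed if $\lambda_s(d_{s^-}) \leq d_s$ for all $s \neq o$. We use $\Cl$ to denote the set of closed tuples, ordered coordinatewise, and we put $[D]= \bigcup_s [d_s]$.
\end{definition}

The sets $[D]$ are the finitely generated substructures of $\M$. The coordinatewise meet of closed tuples is closed, and $[D \wedge E]= [D] \cap [E]$. We write $\tp(\bar{a})$ for the set of atomic formulae satisfied by a finite tuple $\bar{a}$, and call it the atomic type of $\bar{a}$. It belongs to $L$. Two tuples have the same atomic type if and only if an automorphism of $\M$ takes one to the other.

\begin{lemma} \label{Th:Richness}
The structure $\M$ has the following properties.
\begin{itemize}
\item[(i)] If $a \in Z_s$ and $\alpha< \kappa_s$, then some $z \in Z_s$ has $\nu_z(0)=a$ and $\chi(z)= \alpha$.
\item[(ii)] If $D \in \Cl$, then there is a $P \in \Cl$ with $p_s>d_s$ for all $s$, and $\lambda_s(p_{s^-})=p_s$ for all $s \neq o$.
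\item[(iii)] If $D \in \Cl$, then there is a $Q \in \Cl$ with $q_s>d_s$ for all $s$, and $\lambda_s(q_{s^-})=d_s$ for all $s \neq o$.
\item[(iv)] For $s \neq o$, the map $y \mapsto \{x \in Z_s \mid R(x,y)\}$ is injective on $Z_{s^-}$.
\end{itemize}
\end{lemma}

\begin{proof}
In each case we apply Lemma \ref{Th:Completion} to a substructure $[D]$ containing the given points, and embed the result into $\M$ over $[D]$. For (iv), let $y$ and $y'$ be distinct, say with $y \not\leq y'$. By (L2), $\{y\}$ is tame in $[y] \cup [y']$. Lemma \ref{Th:Extension}(i) extends it to a tame set $Y_s$ that contains $y$ and omits both $y'$ and $0$.
\end{proof}

Let $\U$ be the universe of $\mathrm{ZFA}$ built in the usual way inside $L[G]$ by taking the elements of $\M$ as atoms. Let $\N$ be the class of objects that are hereditarily definable in $\U$ from ordinals, finitely many atoms and the structure $\M$. The standard argument for hereditarily ordinal definable sets \cite[Chapter 13]{jec03} shows that $\N$ is a transitive model of $\mathrm{ZFA}$. It includes $L$ and contains $\M$. It also contains every subset of $\N$ that is definable in $\U$ from members of $\N$. Each automorphism of $\M$ extends to an automorphism of $\U$ that fixes $\M$ and all pure sets.

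\begin{lemma} \label{Th:Pure}
If $X \in \N$ and $X \subseteq L$, then $X \in L$.
\end{lemma}

\begin{proof}
Let $X$ be defined in $\U$ from ordinals, $\M$ and a tuple of atoms $\bar{a}$. The construction of $\U$ from $\M$ is uniform, and isomorphic structures give isomorphic universes. The pair $\langle \M, \bar{a} \rangle$ is characterised up to isomorphism as a Fra\"{\i}ss\'{e} limit of $\mathcal{K}$ with a tuple of atomic type $\tp(\bar{a})$. By quantifying over all such pairs we can define $X$ in $L[G]$ from parameters in $L$. The collapse is weakly homogeneous, so $X \in L$.
\end{proof}

\begin{definition}
We say that $D \in \Cl$ supports $x \in \N$ if every automorphism of $\M$ that fixes $D$ also fixes $x$.
\end{definition}

Every member of $\N$ has a support. Note that an automorphism which fixes $D$ fixes $[D]$ pointwise, because of the enumerations $\nu_{d_s}$.

\begin{lemma} \label{Th:LeastSupport}
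Every $x \in \N$ has a least support.
\end{lemma}

\begin{proof}
There are no infinite descending chains in $\Cl$. So it is enough to show that if $A$ and $B$ support $x$, then so does $C= A \wedge B$. Let $g$ be an automorphism that fixes $C$.

Suppose first that $A \wedge gA= C$. Choose closed tuples $P \geq A, gA$ and $Q \geq A, B$. Choose injections $i_1$ and $i_2$ with domain $[Q]$ such that
\begin{itemize}
\item on $[A]$, the map $i_1$ is the identity and $i_2$ agrees with $g$,
\item both maps send $[Q] \setminus [A]$ outside $\M$,
\item $i_1(y)=i_2(z)$ if and only if $y=z \in [B]$.
\end{itemize}
These requirements are compatible because $[A] \cap [B]= [A] \cap [gA]= [C]$. Transport the structure of $[Q]$ along $i_1$ and $i_2$. The two resulting diagrams and $[P]$ have pairwise intersections $[A]$, $[gA]$ and the common image of $[B]$. By Lemma \ref{Th:Gluing} they lie in one member of $\mathcal{K}$, which we embed into $\M$ over $[P]$. Ultrahomogeneity now gives automorphisms $f_1$ and $f_2$ with $f_1A=A$, $f_2A=gA$ and $f_1B=f_2B$. Therefore $x=f_1x=f_2x=gx$.

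For general $g$, again choose $P \geq A, gA$. Attach a new copy of $[A]$ to $[P]$ along $[C]$, and use Lemma \ref{Th:Gluing} in the same way. We obtain an automorphism $f$ that fixes $C$ and has $fA \wedge P= C$. The first case applies to both $f$ and $g^{-1}f$, so $gx=fx=x$.
\end{proof}

For the rest of the construction, $\Pw$, $\preceq$ and $\approx$ are understood in the sense of $\N$. We next show that the subsets of $Z_s$ depend only on parameters from $Z_{s^-}$.

\begin{lemma} \label{Th:Subsets}
Let $s \neq o$ and let $r=s^-$.
\begin{itemize}
\item[(i)] For each tuple of atoms $\bar{a}$, the set $\{\tp(\bar{a}, x) \mid x \in Z_s\}$ belongs to $L$ and has cardinality at most $\kappa_s$ there.
\item[(ii)] Each $X \in \Pw(Z_s)$ is of the form $\{x \in Z_s \mid \tp(a,x) \in \Theta\}$ with $a \in Z_r$ and $\Theta \in L$.
\end{itemize}
\end{lemma}

\begin{proof}
If $D \in \Cl$ and $x \in Z_s$, then the substructure generated by $D$ and $x$ agrees with $[D]$ on all sorts outside $\T_s$. This is because the only functions between different sorts go from parents to children.

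(i) The set is in $L$ by Lemma \ref{Th:Pure}. Fix a copy in $L$ of the substructure generated by $\bar{a}$. Each of the atomic types in question is realised in a bounded diagram of $L$ that extends this copy only in the sorts from $\T_s$. The new points are countable in number and their values under $\chi$ are below $\kappa_s$. So in $L$ such an extension, with a distinguished point, is coded up to isomorphism by an $\omega$-sequence of ordinals below $\kappa_s$. There are $\kappa_s$ such sequences.

(ii) By Lemma \ref{Th:Richness}(ii), $X$ has a support $P$ with $\lambda_t(p_{t^-})=p_t$ for all $t \neq o$. Put $a=p_r$. Suppose that $x, x' \in Z_s$ and $\tp(a,x)= \tp(a,x')$. Let $g$ be an automorphism with $ga=a$ and $gx=x'$. Then $g$ fixes $[p_t]$ pointwise for all $t \in \T_r$.

On the substructure generated by $P$ and $x$, let $j$ be equal to $g$ on the sorts in $\T_s$ and to the identity on the others. By our opening remark, $j$ agrees with $g$ on all sorts in $\T_r$. Every symbol of the language concerns a single sort, or a sort and its parent. These sorts either all belong to $\T_r$ or all lie outside $\T_s$. Hence $j$ is an embedding. It extends to an automorphism that fixes $P$ and takes $x$ to $x'$, so $x \in X \iff x' \in X$. We can therefore take $\Theta= \{\tp(a,x) \mid x \in X\}$, which is in $L$ by Lemma \ref{Th:Pure}.
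\end{proof}

\begin{definition}
A relation $\varepsilon \subseteq Z_s \times Z_{s^-}$ is uniform if it is of the form $\{\langle x,z \rangle \mid \tp(z,x) \in \Theta\}$ with $\Theta \in L$. It is universal if, in addition, every member of $\Pw(Z_s)$ is one of its sections $\varepsilon(z)= \{x \mid x \mathrel{\varepsilon} z\}$.
\end{definition}

Uniform relations and their sections belong to $\N$.

\begin{lemma} \label{Th:Universal}
For each $s \neq o$ there is a universal relation $\varepsilon_s \subseteq Z_s \times Z_{s^-}$.
\end{lemma}

\begin{proof}
Put $r=s^-$. For each atomic type $p$ of an element of $Z_r$, let $\Omega_p$ be the set of all $\tp(a,x)$ with $\tp(a)=p$ and $x \in Z_s$. The function $p \mapsto \Omega_p$ is in $L$ by Lemma \ref{Th:Pure}. By Lemma \ref{Th:Subsets}(i) we can choose, in $L$, lists $\langle \Theta_{p, \alpha} \mid \alpha< \kappa_r \rangle$ of the constructible subsets of each $\Omega_p$. Define
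$$x \mathrel{\varepsilon_s} z \iff \tp(\nu_z(0), x) \in \Theta_{\tp(\nu_z(0)), \chi(z)}.$$
This relation is uniform. It is universal by Lemmata \ref{Th:Subsets}(ii) and \ref{Th:Richness}(i).
\end{proof}

\begin{theorem} \label{Th:Web}
The sets $X_s= \Pw(Z_s)$, for $s \neq o$, form a tangled web of height $h$ in $\N$.
\end{theorem}

\begin{proof}
Lemma \ref{Th:Richness}(iv) gives an injection from $Z_{s^-}$ into $X_s$, and Lemma \ref{Th:Universal} gives a surjection from $Z_{s^-}$ onto $X_s$. Taking images under the first and preimages under the second, we get $\Pw(Z_{s^-}) \preceq \Pw(X_s) \preceq \Pw(Z_{s^-})$. Condition (i) follows by the Cantor--Bernstein Theorem.

For (ii), let $s$ and $s'$ have the same $n+1$ least elements. Put $s_0=s$ and $s_{k+1}=s_k^-$ for $k<n$, and define $s_k'$ in the same way. The nodes $u=s_n$ and $u'=s_n'$ have the same minimum. The map $u \cup v \mapsto u' \cup v$, for $v \subseteq \{0, \ldots, \min u-1\}$, identifies $\T_u$ with $\T_{u'}$. It preserves the cardinals $\kappa_t$ and takes $s_k$ to $s_k'$.

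Let $\M_u$ be the reduct of $\M$ to the sorts in $\T_u$. By (D1), an isomorphism between finitely generated substructures of $\M_u$ remains an isomorphism when the zeros of the other sorts are added. So $\M_u$ is ultrahomogeneous. Adding zeros also shows that its age consists of the copies of all the bounded systems in $L$ that satisfy Definition \ref{Df:Diagram} over the tree $\T_u$. The same holds for $u'$. By the uniqueness of Fra\"{\i}ss\'{e} limits there is, in $\U$, an isomorphism $f: \M_u \longrightarrow \M_{u'}$. We extend $f$ by $\in$-recursion to the sets built from the atoms in $\M_u$.

The atomic type of $f(\bar{a})$ is obtained from that of $\bar{a}$ by a translation that lies in $L$. So $f$ and $f^{-1}$ take uniform relations to uniform relations. Let $k<n$. If $Y \in \Pw(Z_{s_k'})$, then $f^{-1}(Y)$ is a section of $f^{-1}(\varepsilon_{s_k'})$. It therefore belongs to $\N$ and is a section of $\varepsilon_{s_k}$. This shows that $f(\varepsilon_{s_k})$ is universal.

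Let $\pi_0$ be the identity on $Z_s$. For $k<n$ and $z \in Z_{s_{k+1}}$, let
$$\pi_{k+1}(z)= \{\pi_k(x) \mid x \mathrel{\varepsilon_{s_k}} z\}.$$
By induction, $\pi_k$ is a surjection in $\N$ from $Z_{s_k}$ onto $\Pw^k(Z_s)$: the preimage under $\pi_k$ of a member of $\Pw^{k+1}(Z_s)$ lies in $\N$, and so is a section of $\varepsilon_{s_k}$. The maps $f(\pi_k)$ are defined by the same recursion from the universal relations $f(\varepsilon_{s_k})$, so $f(\pi_k)$ has range $\Pw^k(Z_{s'})$. Hence $f$ maps $\Pw^k(Z_s)$ onto $\Pw^k(Z_{s'})$ for all $k \leq n$. It is therefore an isomorphism between the first $n$ types of $\mathcal{T}(X_s)$ and those of $\mathcal{T}(X_{s'})$.
\end{proof}

\section{$\NF$ with finitely many infinite cardinals}

In this section we list the cardinals of the subsets of the sets $X_s$ and deduce our main theorem. For $S \subseteq \T$ we put $Z_S= \prod_{s \in S} Z_s$, so that $Z_\emptyset$ is a singleton. We will show that every subset of $X_s$ is the same size as a finite sum of sets $Z_S \times \mu$, where $\mu \leq \kappa$ is a cardinal of $L$.

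\begin{lemma} \label{Th:Coding}
If $s \neq o$, then $X_s \preceq \Cl \times \kappa$.
\end{lemma}

\begin{proof}
A set $X \in \Pw(Z_s)$ is determined by its least support $D$ together with the set $\{\tp(D,x) \mid x \in X\}$, which lies in $L$. By Lemma \ref{Th:Subsets}(i) we can fix in $L$, for each value of $\tp(D)$, a list of length $\kappa$ of the possibilities for the latter set. Send $X$ to $\langle D, \alpha \rangle$, where $\alpha$ is the first position of that set in its list. This injection is definable in $\U$ from $\M$ and members of $L$, so it belongs to $\N$.
\end{proof}

\begin{definition} \label{Df:Free}
Let $E \leq D$ be closed tuples. Put $b_o=e_o$, and $b_s= e_s \vee \lambda_s(d_{s^-})$ for $s \neq o$. We define
$$S(D/E)= \{s \in \T \mid b_s<d_s\}, \qquad O(D/E)= \{D' \in \Cl \mid \tp(E,D')= \tp(E,D)\}.$$
\end{definition}

Outside $S=S(D/E)$ we have $d_s=b_s$. Working down from the root, we see that $D$ is determined by $E$, $S$ and the restriction $D {\upharpoonright} S \in Z_S$. In particular, $S$ is empty only when $D=E$. The set $O(D/E)$ is the orbit of $D$ under the automorphisms that fix $E$. All of its members give the same $S$, so restriction injects it into $Z_S$.

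Given $E$, every $S \subseteq \T$ arises in this way. To see this, apply Lemma \ref{Th:Richness}(iii) to $E$, and put $d_s=q_s$ for $s \in S$ and $d_s=e_s$ for $s \notin S$.

The next lemma is the purpose of condition (D3).

\begin{lemma} \label{Th:Orbits}
Let $E \leq D$ be closed tuples and suppose that $S=S(D/E)$ is non-empty. Then $Z_S \times \omega \preceq O(D/E)$.
\end{lemma}

\begin{proof}
Let the $b_s$ be as in Definition \ref{Df:Free}, and choose $p_s>d_s$ for each $s \in S$. For each $w \in Z_S$ with $w_s \geq p_s$ for all $s \in S$, let
$$O_w= \{D' \in O(D/E) \mid d_s \vee d_s'= w_s \textrm{ for all } s \in S\}.$$
These sets are pairwise disjoint. We claim that each of them is infinite.

Fix $w$, and put $w_s=d_s$ for $s \notin S$. By (D2) there are finite families $\mathcal{F}_s \subseteq \B_{w_s}$ such that, for each $s \neq o$, the restriction of $R$ to $[w_s] \times [w_{s^-}]$ is a union of products of members of $\mathcal{F}_s$ and $\mathcal{F}_{s^-}$. For $s \in S$, apply (D3) to $b_s<d_s<w_s$ and $\mathcal{F}_s$. This gives a copying map $j_s: [d_s] \longrightarrow [d_s']$ with $d_s \vee d_s'=w_s$, and there are infinitely many choices for $d_s'$. For $s \notin S$, let $j_s$ be the identity on $[d_s]$. In both cases $j_s$ fixes $[b_s]$ pointwise and respects the members of $\mathcal{F}_s$.

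We check that $j= \bigcup_s j_s$ embeds $[D]$ into $\M$. It preserves the structure within each sort, since the $j_s$ are copying maps. It preserves $R$ and its negation by the choice of the $\mathcal{F}_s$. Finally, if $x \leq d_{s^-}$ then $\lambda_s(x) \leq b_s$, and so
$$\lambda_s(j(x))= \lambda_s(x)= j(\lambda_s(x)).$$
Since $e_s \leq b_s$ for all $s$, the embedding $j$ fixes $E$. Thus $j(D) \in O_w$, and the claim follows.

A member of $O_w$ is determined by its restriction to $S$, which lies in $\prod_{s \in S} [w_s]$. The maps $\nu_{w_s}$ enumerate this product. We therefore have an enumeration of $O_w$ in order type $\omega$, without repetitions, that is defined uniformly from $w$.

Now let $\langle z,n \rangle \in Z_S \times \omega$. For $s \in S$, put $w_s= z_s \vee p_s$ and let $m_s$ be least with $\nu_{w_s}(m_s)=z_s$. Code $n$ and the numbers $m_s$ by a single natural number $m$, using a fixed injection. Send $\langle z,n \rangle$ to the $m$-th member of $O_w$. From this value we recover $w$ and $m$, and hence $z$ and $n$. The map is definable from $\M$, $E$, $D$ and the $p_s$, so it belongs to $\N$.
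\end{proof}

\begin{theorem} \label{Th:Classification}
Let $Y \in \N$ be an infinite subset of $\Cl \times \kappa$. Then there are $\mu_S \in \{0, \aleph_0, \aleph_1^L, \ldots, \aleph_{h+1}^L\}$, for $S \subseteq \T$, such that
\begin{equation} \label{Eq:NormalForm}
Y \approx \bigsqcup_{S \subseteq \T} Z_S \times \mu_S.
\end{equation}
\end{theorem}

\begin{proof}
Let $E$ support $Y$. Given $\langle C, \alpha \rangle \in Y$, let $D$ be the least closed tuple above $C$ and $E$, and let $m_s$ be least with $\nu_{d_s}(m_s)=c_s$. Code $\alpha$ and the $m_s$ by one ordinal $\beta< \kappa$, using a fixed injection in $L$. The map $\langle C, \alpha \rangle \mapsto \langle D, \beta \rangle$ is an injection in $\N$ that commutes with the automorphisms fixing $E$. So we may assume that $D \geq E$ whenever $\langle D, \beta \rangle \in Y$.

By Lemma \ref{Th:Pure}, each fibre $\{\beta \mid \langle D, \beta \rangle \in Y\}$ is in $L$. Let $\mu(D)$ be its cardinality in $L$. Using the least constructible bijection between each fibre and its cardinal, we get
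$$Y \approx \{\langle D, \beta \rangle \mid D \geq E \textrm{ and } \beta< \mu(D)\}.$$
Since $E$ supports $Y$, the function $\mu$ is constant on each $O(D/E)$. Let $Y_S$ be the part of the right-hand side on which $S(D/E)=S$. If $Y_S$ is empty, put $\mu_S=0$.

Suppose that $S$ and $Y_S$ are non-empty. There are only finitely many infinite cardinals of $L$ that are at most $\kappa$. So among the tuples $D$ occurring in $Y_S$ we can choose one for which $\aleph_0 \cdot \mu(D)$ is greatest. Call this value $\mu_S$. Restriction to $S$ shows that $Y_S \preceq Z_S \times \mu_S$. On the other hand, Lemma \ref{Th:Orbits} gives
$$Z_S \times \mu_S \approx Z_S \times \omega \times \mu(D) \preceq O(D/E) \times \mu(D) \subseteq Y_S.$$
Hence $Y_S \approx Z_S \times \mu_S$.

Finally, $Y_\emptyset= \{E\} \times \mu(E)$. If $\mu(E)$ is infinite, put $\mu_\emptyset= \mu(E)$. If it is finite then, since $Y$ is infinite, some other $Y_S$ is non-empty. That set has a countably infinite subset in $\N$ and so absorbs $Y_\emptyset$. In this case we put $\mu_\emptyset=0$.
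\end{proof}

\begin{theorem} \label{Th:Gamma}
For every $s \neq o$, $\mathcal{T}(X_s) \models \Gamma$.
\end{theorem}

\begin{proof}
By Lemma \ref{Th:Coding} and Theorem \ref{Th:Classification}, every infinite subset of $X_s$ is the same size as one of the finitely many sums (\ref{Eq:NormalForm}). This proves (a). It also proves (b), since $\mu_S \times 2 \approx \mu_S$ for each coefficient.

We turn to (c). Lemma \ref{Th:Orbits}, applied to a pair with $S(D/E)= \{s\}$, gives $Z_s \times 2 \approx Z_s$. Hence $X_s \times X_s \approx X_s$. Write $X_s$ in the form (\ref{Eq:NormalForm}). Let $U$ be the union of the sets $S$ with $\mu_S \neq 0$, and let $\mu$ be the greatest coefficient. Padding with zeros injects each $Z_S$ with $S \subseteq U$ into $Z_U$. So
$$X_s \preceq Z_U \times \mu \preceq \prod_{\mu_S \neq 0} (Z_S \times \mu_S) \preceq X_s^m \approx X_s,$$
where $m$ is the number of factors. It is therefore enough to prove (c) for $Z_U \times \mu$.

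Let $Y \in \Pw(Z_U \times \mu)$ have support $E$, and choose $D \geq E$ with $S(D/E)=U$. The set $I= \{\alpha< \mu \mid \langle D {\upharpoonright} U, \alpha \rangle \in Y\}$ is in $L$. Replacing $Y$ by its complement if necessary, we may assume that $I$ has cardinality $\mu$ in $L$. Since $E$ supports $Y$, we have $\langle D' {\upharpoonright} U, \alpha \rangle \in Y$ for all $D' \in O(D/E)$ and $\alpha \in I$. Moreover $Z_U \preceq O(D/E)$, by Lemma \ref{Th:Orbits} if $U$ is non-empty and trivially otherwise. Thus $Z_U \times \mu \preceq O(D/E) \times I \preceq Y$, and so $Y \approx Z_U \times \mu$.
\end{proof}

We can now let $h$ vary.

\begin{theorem} \label{Th:Main}
$\NF+\mathrm{(A)}+\mathrm{(B)}+\mathrm{(C)}$ is consistent.
\end{theorem}

\begin{proof}
Let $\Sigma$ be a finite set of $\mathcal{L}_{\TST}$-sentences, and take $h$ from Lemma \ref{Th:Ramsey}. By that lemma and Theorems \ref{Th:Web} and \ref{Th:Gamma}, the theory
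$$\TST+ \Gamma+ \{\phi \iff \phi^+ \mid \phi \in \Sigma\}$$
has a model in a forcing extension of $L$. Consistency is an arithmetical property, so this theory is consistent. By compactness, $\Gamma$ is consistent with $\TST+\mathrm{Ambiguity}$. The result follows from Theorem \ref{Th:Specker}.
\end{proof}

Combining this with the existence of an $\omega$-model of $\NF$ \cite{hw} gives the independence result promised in the introduction.

\begin{corollary}
$\NF$ neither proves nor refutes that there are infinitely many infinite cardinals. \qed
\end{corollary}

The finite cardinals are well-ordered and lie below all of the infinite ones. So (A) has the following further consequence.

\begin{corollary}
It is consistent with $\NF$ that the ordering of the cardinals is well-founded and that some natural number bounds the sizes of all its antichains. \qed
\end{corollary}

In view of \cite{spe53}, the implication from a finite bound on antichains to the Axiom of Choice, which holds in $\mathrm{ZF}$ \cite{fo08}, is therefore not provable in $\NF$. Note that in any model of $\NF+\mathrm{(A)}$ the number of infinite cardinals is non-standard. This is reflected in our construction, where the number of sums (\ref{Eq:NormalForm}) grows with $h$, and hence with the fragment of Ambiguity that is to be satisfied.

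\begin{thebibliography}{99}

\bibitem{fo08}
David Feldman and Mehmet Orhon, with an appendix by Andreas Blass.
\newblock Generalizing Hartogs' trichotomy theorem.
\newblock arXiv:0804.0673, 2008.

\bibitem{for95}
Thomas~E. Forster.
\newblock {\em Set Theory with a Universal Set}, second edition.
\newblock Oxford Logic Guides 31. Oxford University Press, 1995.

\bibitem{for21}
Thomas~E. Forster.
\newblock Scrapbook on set theory with a universal set.
\newblock Notes, University of Cambridge, December 2021.

\bibitem{hod93}
Wilfrid Hodges.
\newblock {\em Model Theory}.
\newblock Cambridge University Press, 1993.

\bibitem{hol95}
M.~Randall Holmes.
\newblock The equivalence of NF-style set theories with ``tangled'' type theories; the construction of $\omega$-models of predicative NF (and more).
\newblock {\em Journal of Symbolic Logic}, 60:178--190, 1995.

\bibitem{hw}
M.~Randall Holmes and Sky Wilshaw.
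\newblock New Foundations is consistent.
\newblock arXiv:1503.01406. (Tangled webs appear in Holmes's earlier versions.)

\bibitem{jec73}
Thomas Jech.
\newblock {\em The Axiom of Choice}.
\newblock North-Holland, 1973.

\bibitem{jec03}
Thomas Jech.
\newblock {\em Set Theory}, third edition.
\newblock Springer, 2003.

\bibitem{jen69}
Ronald~B. Jensen.
\newblock On the consistency of a slight (?) modification of Quine's New Foundations.
\newblock {\em Synthese}, 19:250--263, 1969.

\bibitem{mck15}
Zachiri McKenzie.
\newblock Automorphisms of models of set theory and extensions of NFU.
\newblock {\em Annals of Pure and Applied Logic}, 166:601--638, 2015. arXiv:1309.4631.

\bibitem{mon73}
G.~P. Monro.
\newblock Models of ZF with the same sets of sets of ordinals.
\newblock {\em Fundamenta Mathematicae}, 80:105--110, 1973.

\bibitem{plo69}
Jacob~M. Plotkin.
\newblock Generic embeddings.
\newblock {\em Journal of Symbolic Logic}, 34:388--394, 1969.

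\bibitem{qui37}
Willard V.~O. Quine.
\newblock New foundations for mathematical logic.
\newblock {\em American Mathematical Monthly}, 44:70--80, 1937.

\bibitem{spe53}
Ernst~P. Specker.
\newblock The axiom of choice in Quine's New Foundations for mathematical logic.
\newblock {\em Proceedings of the National Academy of Sciences, U.S.A.}, 39:972--975, 1953.

\bibitem{spe62}
Ernst~P. Specker.
\newblock Typical ambiguity.
\newblock In E.~Nagel, P.~Suppes and A.~Tarski, editors, {\em Logic, Methodology and Philosophy of Science}, pages 116--124. Stanford University Press, 1962.

\end{thebibliography}

\end{document}
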